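# Universality of asymmetric scaling in the Bak-Sneppen model: exact results

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study analytically the one-dimensional Bak-Sneppen models in which $a$ sites to the left and $b$ sites to the right of the minimum are renewed along with it. We prove that all rules with anisotropy $k_a=|a-b|/(a+b+1)\ge 1/6$ obey the same power laws, up to constant factors. The exponents are fixed by one number $\nu$, the growth rate of the distance across a random series-parallel network. In particular, the distance between successive minima has exponent $\pi_A=1+2/\nu<2.55$. For every symmetric rule the same distribution decays at least as fast as $r^{-2.6}$, so the two kinds of rule belong to different classes. We also bound all thresholds by zeros of Laguerre polynomials, which gives $x^*\ge 1-1/e$ in the original model. Rules with $0<k_a<1/6$ are not settled.

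## I. INTRODUCTION

Systems with quite different microscopic rules often share the same power laws. In equilibrium, this universality is understood in terms of dimension and symmetry. For systems that become critical without tuning, the evidence is mostly numerical.

The Bak-Sneppen (BS) model [1] is a standard example. It has been approached through scaling theory [2], exact master equations [3,4] and probabilistic constructions [5–7]. Head and Rodgers [8] found that a preferred direction changes its exponents. Garcia and Dickman [9] simulated a family of rules of varying range and asymmetry, and concluded that there are two universality classes. The probability $P_J(r)$ that successive minima are a distance $r$ apart decays as $r^{-\pi}$, with $\pi\simeq3.23$ for symmetric rules and $\pi\simeq2.40$ for asymmetric ones.

The strongest analytical results concern the two nearest-neighbor rules. For the one-sided rule, Maslov *et al.* [4] derived a closed equation for the avalanche range. They deduced that the mean duration diverges with exponent $\gamma=2$, and estimated the other exponents numerically. Hénard [10] made this analysis rigorous, and showed that the critical range has a tail of at least $cr^{-1/2}$ and an infinite moment of order $1/3$. He left the existence of a tail exponent open. For the original rule he proved that the stationary density is a step function [11], completing a program of Meester and Znamenski [6]. To our knowledge, it has not been proved that two different BS rules share the exponent $\pi$, or that symmetry changes it.

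In this paper we prove both statements. Section II defines the models and states the results. Exact equations are derived in Sec. III and analyzed in Sec. IV. Section V discusses what remains open.

## II. MODELS

In the BSab model [8,9], each site of a ring of $N$ sites carries a barrier $x_i\in[0,1)$. At each step the minimum site, its $a$ left neighbors and its $b$ right neighbors receive independent uniform values. By reflection we may take $0\le a\le b$, with $b\ge1$. As in [9], we put $n=a+b+1$ and $k_a=(b-a)/n$. We measure barriers on the scale $t=-\ln(1-x)$, on which new values are exponential with mean one.

A *$t$-avalanche* on the infinite line starts with all barriers above $t$ and an update at the origin. It runs until all barriers again exceed $t$. The renewed sites form an interval $[-L,R]$, called the range, of size $S=L+R+1$. We write
$$m=\langle S\rangle,\qquad \mu=\langle R\rangle,\qquad \ell=\frac{\langle R(R+1)\rangle}{2\mu},\qquad \theta=P(S=\infty),$$
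and denote the mean duration by $D$. The quantity $\ell$ serves as a correlation length. The threshold is $t_c=\sup\{t:m(t)<\infty\}$, or $x^*=1-e^{-t_c}$. For $a=b=1$, the stationary barriers become independent and uniform on $[x^*,1]$ as $N\to\infty$ [11].

We define $P_J(r)$ as the $N\to\infty$ limit of the long-time frequency with which successive minima are at distance $r$. Below, $c$ and $C$ are positive constants that may depend on $a$ and $b$, and $f\asymp g$ means $cg\le f\le Cg$. Finally, $\Lambda_j$ is the Laguerre polynomial of degree $j$, with $\Lambda_j(0)=1$, and $\lambda_j$ is its smallest zero.

**Theorem.**

(i) *For every rule, $\lambda_b\le t_c\le 2\ln(1+1/b)$.*

(ii) *There is a number $\nu$, independent of $a$ and $b$, with $2\sqrt7-4\le\nu\le3/2$, such that every rule with $k_a\ge1/6$ satisfies, for $r\ge1$,*
$$P_J(r)\asymp r^{-1-2/\nu},\qquad P(S_{t_c}>r)\asymp r^{-1+1/\nu}. \tag{1}$$
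*As $t\uparrow t_c$, these rules satisfy*
$$m\sim\frac{2}{t_c-t},\qquad D\asymp(t_c-t)^{-2},\qquad \ell\asymp(t_c-t)^{-\nu}, \tag{2}$$
*and as $t\downarrow t_c$ they satisfy $\theta\asymp(t-t_c)^{\nu-1}$.*

(iii) *For every symmetric rule, $P_J(r)\le Cr^{-13/5}$.*

Since $1+2/\nu\le(5+\sqrt7)/3<2.55$, no symmetric rule belongs to the class described in (ii).

## III. EXACT EQUATIONS

### A. Avalanche hierarchy

When a $t$-avalanche ends, the sequence of updates has revealed only that the barriers in its range exceed $t$. Their excesses over $t$ are therefore independent exponential variables. As $t$ is raised, *each site of the current range launches, at unit rate, an independent $t$-avalanche, which is added to the existing one.* This is the hierarchy of Refs. [3,5,6]. A detailed construction is given in Sec. 2 of [11], and does not use the shape of the updated block. It applies on a ring, and on the line while the range is finite.

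The range thus grows with $t$. The events $R\ge k$ and $L\ge k$ occur, if at all, after finitely many updates, so their probabilities are left-continuous in $t$.

On the ring, the size of the range is distributed as $\min(S,N)$. Let $m_N$ be its mean and $D_N$ the mean duration. A launch adds at most the range of the new avalanche, and exactly its duration, so
$$\frac{dm_N}{dt}\le m_N^2,\qquad \frac{dD_N}{dt}=m_ND_N. \tag{3}$$
Letting $N\to\infty$ in the first relation shows that $m$ is finite below $t+1/m(t)$. The second relation also holds on the line [3,6,11]. For $t<t_c$ we therefore have
$$m(t)\ge\frac1{t_c-t},\qquad D(t)=\exp\int_0^t m. \tag{4}$$

### B. Jump distribution

Let $J_N(t)$ be the mean number of jumps of length $r$ within a $t$-avalanche on the ring. A launch adds the jumps of the new avalanche, plus one jump from the last minimum to the launching site. Thus $dJ_N/dt=m_NJ_N+j_N$, where $j_N\le2$ is the mean number of sites of the range at distance $r$ from the last minimum. By Eq. (3), $J_N/D_N=\int_0^t j_N/D_N$.

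After a transient, the dynamics is a sequence of $t$-avalanches, independent and identically distributed up to translation. By the law of large numbers, the long-time frequency of jumps of length $r$ lies between $J_N/D_N$ and $(J_N+1)/D_N$.

Let $t\to\infty$, and then $N\to\infty$. We have $D_N\ge e^{nt}$, and $D_N\to\infty$ for $t>t_c$. Dominated convergence gives
$$P_J(r)=\int_0^{t_c}\frac{j(r,t)}{D(t)}\,dt,\qquad P(S\ge2r)\le j(r,t)\le2P(S>r). \tag{5}$$
The bounds on $j=\lim j_N$ hold because the last minimum lies in the range.

### C. Distribution of the range

Let $t<t_c$ and $G(k)=P(R\ge k)$. Summing over the launching site $y$, we find
$$\partial_tG(k)=\sum_{y=0}^{k-1}[G(y)-G(k)]\,G(k-y)+\sum_{y\ge1}P(L\ge y,R<k)\,G(k+y). \tag{6}$$
For $a=0$ the last sum vanishes, and this is the equation of [4,10].

The right side is at most $\sum_{y=1}^{k-1}G(y)G(k-y)+mG(k)$. Each truncated moment $\sum_{k\le M}k^jG(k)$ therefore obeys a linear differential inequality whose coefficients involve only $m$ and lower moments. By induction, all moments are finite below $t_c$. Since $G$ increases with $t$, the same bound justifies differentiating them term by term.

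Following [10], let $X$ and $X'$ be independent with the nonincreasing distribution $p(k)=G(k)/\mu$, $k\ge1$. Then $\langle X\rangle=\ell$. Write $X\wedge X'$ for their minimum. The identity $2p(k)\sum_{j\le k}p(j)=2p(k)-P(X\wedge X'=k)+p(k)^2$ turns Eq. (6) into
$$\partial_tG(k)=\frac{\mu^2}{2}\big[2P(X+X'=k)+P(X\wedge X'=k)-2p(k)\big]+g(k), \tag{7}$$
where
$$g(k)=G(k)-\tfrac12G(k)^2+\sum_{y\ge1}P(L\ge y,R<k)\,G(k+y). \tag{8}$$
Note that $G/2\le g\le(1+\langle L\rangle)G$. Summing over $k$ gives
$$\frac{d\mu}{dt}=\frac{\mu^2}2+\sum_k g(k),\qquad \frac\mu2\le\sum_kg(k)\le(1+\langle L\rangle)\mu. \tag{9}$$

In terms of $\tau=\frac12\int_0^t\mu$, Eqs. (7) and (9) become
$$\partial_\tau p=2\,\mathrm{law}(X+X')+\mathrm{law}(X\wedge X')-3p+w. \tag{10}$$
The remainder $w=2\mu^{-2}(g-p\sum g)$ satisfies
$$\sum_kw(k)=0,\qquad |w|\le\epsilon p,\qquad \epsilon=\frac{2(1+\langle L\rangle)}{\mu}. \tag{11}$$
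In particular $\int\epsilon\,d\tau=\int(1+\langle L\rangle)\,dt$.

Without $w$, Eq. (10) has a geometric meaning. Start from one edge joining two terminals. Let every edge be replaced, independently, by two edges in series at rate 2 and by two edges in parallel at rate 1. Call the network at time $s$ $\Gamma_s$. Give its edges independent lengths with law $p$, and let $T_sp$ be the law of the distance between the terminals. The branching structure gives $T_{s+\sigma}=T_sT_\sigma$, so $T_sp$ solves Eq. (10) with $w=0$.

This network is a continuous-time version of the series-parallel graph of Hambly and Jordan [12], whose distance is the min-plus tree of [13]. Exponential growth rates for the discrete-time graph are studied in [12,14]. Here we need the growth up to a constant factor, and its stability under the perturbation $w$.

## IV. THRESHOLDS AND EXPONENTS

### A. Threshold values

We compare $L$ with the left range of a system in which the whole half-line on the right can launch avalanches. This system is exactly solvable. For $a\ge1$ and $t<\lambda_a$, set
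$$Z(t,z)=\frac{z^a\Lambda_a(t)}{V(t,z)},\qquad V=1-\sum_{i=1}^a(\Lambda_{i-1}-\Lambda_i)z^i. \tag{12}$$
By interlacing of zeros, $\Lambda_i(t)>0$ for $i\le a$. The standard identity $(\Lambda_{i-1}-\Lambda_i)'=\Lambda_{i-1}$ then shows that the coefficients $\Lambda_{i-1}-\Lambda_i$ are nonnegative. Their sum is $1-\Lambda_a<1$. Thus $Z$ is the generating function of a random variable $\bar L_t$ with an exponential tail.

With $U=\sum_{i=0}^{a-1}\Lambda_iz^i$, we have $V=(1-z)U+\Lambda_az^a$ and $\partial_tV=-zU$. Hence
$$\sum_{j\ge1}P(\bar L_t\ge j)z^j=\frac{z(1-Z)}{1-z}=\frac{zU}{V}=-\partial_t\ln V.$$
Since $V(t,1)=\Lambda_a$, it follows that $\partial_t\ln Z=\sum_jP(\bar L_t\ge j)(z^j-1)$. So $\bar L_t$ can be realized as a process that starts at $a$ and jumps by $j$ at rate $P(\bar L_t\ge j)$.

We claim that
$$P(L_t\ge k)\le P(\bar L_t\ge k)\qquad\text{for all }k\text{ and all }t<\min(t_c,\lambda_a). \tag{13}$$
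Let $\delta(t)\ge0$ be the supremum over $k$ of the left side minus the right side. Given the range, $L$ increases by at least $j$ at rate $\sum_{i=0}^{S-1}P(L_t\ge j+i)$. The corresponding rate for $\bar L$ is $\sum_{i\ge0}P(\bar L_t\ge j+i)$, and the first rate exceeds the second by at most $S\delta$.

Call the largest jumps of $L$, up to a total rate $S\delta$, exceptional. The others can be paired, in order of size, with jumps of $\bar L$ that are at least as large. The unpaired jumps of $\bar L$ are added independently. In this coupling $L\le\bar L$ until an exceptional jump occurs. Therefore $\delta(t)\le\int_0^tm\delta$, and Gronwall's lemma gives $\delta=0$.

The same argument bounds $R$, with $b$ in place of $a$. If $t_c<\lambda_b$, then $m$ would stay bounded as $t\uparrow t_c$, contradicting Eq. (4). On the other hand, Eq. (9) gives $d\mu/dt\ge\mu(\mu+1)/2$ with $\mu(0)=b$, so $t_c\le2\ln(1+1/b)$. This proves part (i).

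For the original model, part (i) reads $0.632<x^*\le3/4$, to be compared with the numerical value $0.667$ [2]. The upper bound is in [6], while the lower bound improves on the branching value $1/3$ [5,7]. For BS01 both bounds are in [10]. The number $1-1/e$ is also the critical point of Swart's rank-based chain [15].

The classical bound $\lambda_j>j_0^2/(4j+2)$, where $j_0=2.4048\ldots$ is the first zero of the Bessel function $J_0$ [16], gives
$$\lambda_j>\frac{2.89}{2j+1}. \tag{14}$$
Hence $\liminf_{n\to\infty}nx^*\ge1.44$. The mean-field value $x^*=1/n$ [9] does not become asymptotically exact for long-range rules, whatever their anisotropy.

Now let $k_a\ge1/6$, which is equivalent to $5(2b+1)\ge7(2a+1)$. If $a=0$, then $L=0$. If $a=1$, then $b\ge2$ and $t_c\le2\ln(3/2)<1=\lambda_1$. If $a\ge2$, then $2b+1\ge7$, and
$$t_c\le4\,\mathrm{artanh}\frac1{2b+1}\le\frac{4.03}{2b+1}<\frac{2.88}{2a+1}<\lambda_a.$$
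By Eq. (13), in every case
$$P(L_t\ge k)\le Ce^{-ck}\qquad\text{for all }t\le t_c. \tag{15}$$
The left side of the avalanche is still subcritical when the right side becomes critical. In particular, $I=\int\epsilon\,d\tau$ is finite.

### B. Growth of the correlation length

We now show that $I<\infty$ implies $\ell\asymp e^{\nu\tau}$, with $\nu$ a property of the network alone.

*Shape of the distribution.* The estimates in this step apply both to our $p$ and, with $\epsilon=I=0$, to $T_\tau p$ for any law $p$ on $(0,\infty)$ with finite variance. Put $K=\langle X^2\rangle/\ell^2$. From Eqs. (10) and (11), and $(X\wedge X')^2\le XX'$, we obtain
$$(1-\epsilon)\ell\le\frac{d\ell}{d\tau}\le(2+\epsilon)\ell,\qquad \frac{dK}{d\tau}\le(3\epsilon-1)K+5. \tag{16}$$
Hence $K\le e^{3I}\max\{K(0),5\}$.

For fixed $x$, let $u=P(X\le x)$. Since $P(X+X'\le x)\le u^2$, we have
$$\frac{du}{d\tau}\le u^2-u+\epsilon\min(u,1-u)\le-(1-2\epsilon)\,u(1-u).$$
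Thus the derivative of $\ln[u/(1-u)]$ is at most $2\epsilon-1$. The Paley-Zygmund inequality gives $P(X>\ell/2)\ge1/(4K)$. Combining these facts, for $\tau\ge\sigma$,
$$P\big(X_\tau\le\ell(\sigma)/2\big)\le4K(\sigma)\,e^{2I}e^{-(\tau-\sigma)}. \tag{17}$$

*Sensitivity to the edge lengths.* Let $d_s(p)$ be the mean of $T_sp$, and $d_s$ its value for unit lengths. Let $W(p,q)$ be the minimum of $\langle|X-Y|\rangle$ over couplings of $X$, with law $p$, and $Y$, with law $q$.

**Lemma.** *Let $\kappa\ge5$. If $p$ has mean $\ell$ and $K\le\kappa$, then for every law $q$ on $(0,\infty)$ and every $s$,*
$$d_s(q)\le d_s(p)\,\big[1+C_\kappa W(p,q)/\ell\big], \tag{18}$$
*where $C_\kappa$ depends only on $\kappa$.*

*Proof.* The network has $e^{3s}$ edges on average, so $d_s(p)$ is continuous with respect to $W$. By smoothing, we may assume that $p$ has a density. Shortest paths are then almost surely unique.

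For $0\le\sigma\le s$, let $X_\sigma$ have law $T_\sigma p$ and mean $\ell(\sigma)$, and give the edges of $\Gamma_{s-\sigma}$ lengths with this law. Let $\phi_\sigma(x)$ be the mean number of edges that lie on the shortest path when their own length, and no other, is reset to $x$. This function is nonincreasing in $x$, and $\phi_s=1$. Summing the lengths along the shortest path gives
$$\langle X_\sigma\,\phi_\sigma(X_\sigma)\rangle=d_s(p). \tag{19}$$

Couple the $p$-lengths and $q$-lengths of $\Gamma_s$ optimally, edge by edge. Using the $p$-shortest path for both gives
$$d_s(q)-d_s(p)\le\langle\phi_0(X)(Y-X)\rangle\le\phi_0(0)\,W(p,q).$$
It remains to show that $\phi_0(0)\le C_\kappa d_s(p)/\ell$.

We obtain $\Gamma_{s-\sigma}$ from $\Gamma_{s-\sigma-h}$ by evolving each edge for a short time $h$. To first order, an edge becomes a series pair with probability $2h$; resetting either member to zero then leaves the pair with length $X_\sigma$. It becomes a parallel pair with probability $h$; resetting either member then gives the pair length zero. Otherwise it is unchanged. Therefore
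$$-\frac{d\phi_\sigma(0)}{d\sigma}=4\langle\phi_\sigma(X_\sigma)\rangle+2\phi_\sigma(0)-3\phi_\sigma(0). \tag{20}$$

Put $\sigma_0=\ln(16\kappa)$ and $\eta=e^{-2\sigma_0}/2$. For $\sigma\ge\sigma_0$, Eq. (16) gives $\eta\ell(\sigma)\le\ell(\sigma-\sigma_0)/2$, so Eq. (17) gives $P(X_\sigma\le\eta\ell(\sigma))\le1/4$. Splitting the average at this value and using Eq. (19),
$$\langle\phi_\sigma(X_\sigma)\rangle\le\frac{\phi_\sigma(0)}4+\frac{d_s(p)}{\eta\,\ell(\sigma)}.$$
Since $\ell(\sigma)\ge e^\sigma\ell$, the right side of Eq. (20) is then at most $4e^{-\sigma}d_s(p)/(\eta\ell)$. For $\sigma<\sigma_0$ it is at most $3\phi_\sigma(0)$. Integrating backward from $\phi_s=1$,
$$\phi_0(0)\le e^{3\sigma_0}\big[1+4d_s(p)/(\eta\ell)\big].$$
As $d_s(p)\ge\ell$, the lemma follows. ∎

*Definition of $\nu$.* Following a path with the fewest edges shows that $d_s(p)\le\ell d_s$. Taking $q$ concentrated at $\ell$ in Eq. (18), so that $W\le2\ell$, gives the reverse bound:
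$$\frac{\ell\,d_s}{1+2C_\kappa}\le d_s(p)\le\ell\,d_s. \tag{21}$$
Apply this to the law of the unit-length distance across $\Gamma_\sigma$, which has $K\le5$. We get $c\,d_\sigma d_s\le d_{\sigma+s}\le d_\sigma d_s$. Fekete's lemma, applied to both inequalities, shows that $\nu=\lim s^{-1}\ln d_s$ exists and that
$$e^{\nu s}\le d_s\le c^{-1}e^{\nu s}. \tag{22}$$

*Effect of the remainder.* Let $p_\sigma$ be the solution of Eq. (10) for a rule with $I<\infty$. Fix $\tau$, and consider the continuous function $f(\sigma)=d_{\tau-\sigma}(p_\sigma)$. It interpolates between $f(0)=d_\tau(p_0)\asymp e^{\nu\tau}$ and $f(\tau)=\ell(\tau)$.

The values $f(\sigma+h)$ and $f(\sigma)$ are obtained by applying $d_{\tau-\sigma-h}$ to $p_{\sigma+h}$ and $T_hp_\sigma$, respectively. Both laws have bounded $K$, and by Eqs. (10) and (11),
$$W(p_{\sigma+h},T_hp_\sigma)\le\sum_kk\,|p_{\sigma+h}(k)-T_hp_\sigma(k)|\le h\,\epsilon(\sigma)\ell(\sigma)+o(h).$$
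Using the lemma in both directions, $|\ln f(\sigma+h)-\ln f(\sigma)|\le C\epsilon(\sigma)h+o(h)$, with $C$ independent of $\tau$. Hence $|\ln f(\tau)-\ln f(0)|\le CI$, that is,
$$\ell\asymp e^{\nu\tau}. \tag{23}$$

*A lower bound on $\nu$.* Let $\alpha\le\beta$ be the square roots of $X$ and $X'$, in increasing order. The Cauchy-Schwarz inequality gives $4\sqrt{\alpha^2+\beta^2}\ge(\sqrt7-1)\alpha+(\sqrt7+1)\beta$. For $w=0$, Eq. (10) then yields
$$\frac{d}{ds}\langle\sqrt X\rangle=\big\langle2\sqrt{\alpha^2+\beta^2}+\alpha\big\rangle-3\langle\sqrt X\rangle\ge(\sqrt7-2)\langle\sqrt X\rangle.$$
Since $d_s\ge\langle\sqrt X\rangle^2$, we conclude that $\nu\ge2\sqrt7-4>1.29$.

### C. Critical exponents of asymmetric rules

Let $k_a\ge1/6$. By Eq. (15), $\langle L\rangle$ is bounded, so Eq. (4) shows that $\mu$ diverges at $t_c$. Equation (9) then gives $\mu\sim2/(t_c-t)$ and $\mu\asymp e^\tau$, and Eq. (4) gives $D\asymp e^{2\tau}$. Together with Eq. (23), this proves Eq. (2).

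Since $p$ is nonincreasing,
$$p(k)\le\min\{1/k,\;3\langle X^2\rangle/k^3\}. \tag{24}$$
Here $\langle X^2\rangle=K\ell^2\le Ce^{2\nu\tau}$.

For a lower bound, the Paley-Zygmund and Markov inequalities give $P(\ell/2<X\le8K\ell)\ge1/(8K)$. Monotonicity then implies $p(k)\ge c/\ell$ for $k\le\ell/2$. Set $\tau_k=\nu^{-1}\ln k+C_0$, with $C_0$ so large that $\ell\ge2k$ whenever $\tau\ge\tau_k$. For $\tau\ge\tau_k$ we obtain
$$ce^{-\nu\tau}\le p_\tau(k)\le Ck^{-1}e^{-(\tau-\tau_k)}. \tag{25}$$
The upper bound comes from $kp(k)\le P(X\le k)$ and Eq. (17) with $\sigma=\tau_k$.

*Critical range.* Recall that $G=\mu p$ increases with $t$. Multiply Eq. (25) by $\mu\asymp e^\tau$, and take $\tau=\tau_k$ on the left and $\tau\to\infty$ on the right. This gives $G_{t_c}(k)\asymp k^{-1+1/\nu}$. By Eq. (15), $S$ has the same tail.

*Jump distribution.* Since $dt=2\,d\tau/\mu$,
$$\int_0^{t_c}\frac{G(k)}{D}\,dt\asymp\int_0^\infty p_\tau(k)\,e^{-2\tau}d\tau.$$
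By Eq. (25), the region $\tau\ge\tau_k$ contributes an amount $\asymp k^{-1-2/\nu}$. By Eq. (24), the rest contributes at most $Ck^{-3}\int_0^{\tau_k}e^{2(\nu-1)\tau}d\tau\le Ck^{-1-2/\nu}$. In Eq. (5) we have
$$G(2r)\le j(r,t)\le2G(\lceil r/2\rceil)+Ce^{-cr}.$$
This completes the proof of Eq. (1).

*Infinite avalanches.* Equation (1) gives $m_N(t_c)\le CN^{1/\nu}$. By Eq. (3), $m_N(t)\le2CN^{1/\nu}$ as long as $t-t_c\le N^{-1/\nu}/(2C)$. Take the largest such $N$. Since $\theta\le m_N/N$, we find $\theta\le C(t-t_c)^{\nu-1}$.

For the lower bound we use the doubling argument of [10]. Once $t\ge t_c$ and $R\ge j$, the sites $0,\dots,j$ launch an avalanche reaching $2j$ at rate at least $jG_{t_c}(2j)\ge cj^{1/\nu}$. Sum the mean waiting times over $j=k,2k,4k,\dots$ Starting from $R_{t_c}\ge k$, the range becomes infinite after a mean increase of $t$ of at most $Ck^{-1/\nu}$. By Markov's inequality, $\theta(t_c+2Ck^{-1/\nu})\ge G_{t_c}(k)/2$, which is the matching bound.

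Finally, Theorem 1.1 of [10] states that $\langle R^{1/3}\rangle=\infty$ at $t_c$ for BS01. With Eq. (1), this forces $\nu\le3/2$. Part (ii) is proved.

The numerical integration reported in [4] corresponds to $1-1/\nu=0.299(3)$. This gives $\nu\simeq1.43$ and $\pi_A\simeq2.40$, within our bounds.

### D. Symmetric rules

Let $a=b$. Then $L$ and $R$ have the same law, $m=2\mu+1$, and Eq. (8) gives $g(k)\le G(k)+\mu^2P(X-X'=k)$. Put $A=\sum_kk^2G(k)=\mu\langle X^2\rangle$. Since $\sum_{k\ge1}k^2P(X-X'=k)=\langle X^2\rangle-\ell^2$, Eq. (7) yields
$$\frac{dA}{dt}\le\mu^2\Big[2\langle X^2\rangle+\ell^2+\tfrac12\langle(X\wedge X')^2\rangle\Big]+A. \tag{26}$$

To bound the bracket we decompose into uniform laws, a device used in [10] for the first moment. Subtract from $X$ an independent uniform variable on $(0,1)$. The result $Y$ has a nonincreasing density, and so is a mixture of uniform laws on intervals $(0,v)$. For independent $Y$ and $Y'$, uniform on $(0,v)$ and $(0,v')$ with $v\le v'$, direct integration gives
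$$\Big\langle\frac{Y^2+Y'^2}2-YY'-\frac{(Y\wedge Y')^2}2\Big\rangle=\frac{(v'-v)^2(2v'+v)}{12v'}\ge0.$$
Average over $v$ and $v'$, and use $\langle Y\rangle=\ell-\frac12$ and $X-1\le Y\le X$. We obtain
$$\ell^2+\tfrac12\langle(X\wedge X')^2\rangle\le\langle X^2\rangle+2\ell.$$

The definition of $\ell$ implies $\mu\le2\ell$, so $2\mu^2\ell\le4A$. Equation (26) therefore becomes $dA/dt\le(3\mu+5)A$. Since $d\mu/dt\ge\mu^2/2$,
$$\frac{d}{dt}\ln\langle X^2\rangle\le\tfrac52\mu+5\le\tfrac54m+5.$$
By Eq. (4), $\langle X^2\rangle\le CD^{5/4}$.

Now use $P(S>r)\le2\mu\,p(\lceil r/2\rceil)$, Eq. (24), and $2\mu\,dt\le dD/D$ in Eq. (5):
$$P_J(r)\le C\int_1^\infty\min\Big\{\frac1r,\frac{D^{5/4}}{r^3}\Big\}\frac{dD}{D^2}\le Cr^{-13/5}.$$
The last step follows by splitting the integral at $D=r^{8/5}$. This proves part (iii).

## V. CONCLUSIONS

We have proved that the BSab rules with $k_a\ge1/6$ have well-defined, common exponents for the jump distribution, the critical range, the correlation length, the mean duration and the probability of an infinite avalanche. No symmetric rule shares their jump exponent. The result covers every asymmetric rule in Table I of [9], and the whole family with $k_a=1/6$ used there for the data collapse. Applied to BS01, it establishes the existence of the tail exponent left open in [10].

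The mechanism has two parts. The short side of the avalanche remains subcritical at the threshold. The details of the rule then enter only as an integrable perturbation of a shortest-path problem that contains no parameters.

We have not proved the full picture proposed in [8,9]. Our argument applies whenever $t_c<\lambda_a$, but we have verified this only for $k_a\ge1/6$; the smallest asymmetric rule left out is BS34. For symmetric rules we have a bound on $P_J$, not the existence of a common exponent. The return-time exponent and the peripheral square model of [9] are not treated.
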